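\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wto}{\rightharpoonup}

\title{Stationary $p$-harmonic maps and minimal submanifolds\\ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

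\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold and let $2\le k<\dim M$. We study stationary $p$-harmonic maps $M\to S^{k-1}$ as $p$ increases to $k$, with energy of order at most $1/(k-p)$. We prove the asymptotically sharp estimate
\[
(k-p)\int|\nabla u|^p\log|\nabla u|\le(1+o(1))\int|\nabla u|^p .
\]
When equality holds in the limit, all of the normalized energy concentrates on a stationary rectifiable varifold of codimension $k$. Its density is a finite sum of energies of $k$-harmonic self-maps of $S^{k-1}$.

We then show that suitably chosen min-max maps attain equality. Thus $p$-harmonic maps produce a nontrivial generalized minimal submanifold in every closed manifold and in every codimension $k\ge2$. In codimension two the varifold is integral.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns stationary $p$-harmonic maps as $p$ increases to an integer $k$. For $k-1<p<k$, the singular set of such a map into a sphere has codimension at least $k$, and a singularity like $x/|x|$ carries energy of order $1/(k-p)$. One may therefore hope that the energy, multiplied by $k-p$, converges to the area of a minimal submanifold of codimension $k$. For arbitrary stationary maps this is false. We find a sharp inequality whose equality case guarantees it, and we construct maps that attain equality. See Theorem \ref{th_main} for the conclusion.

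\subsection{Definitions and Notation}

Fix a closed connected Riemannian manifold $M$ of dimension $m$ and an integer $2\le k<m$. Throughout,
\[
n=m-k,\qquad k-\tfrac12\le p<k,\qquad \delta=k-p .
\]
A map $u\in W^{1,p}(M,S^{k-1})$ is \emph{weakly $p$-harmonic} if $-\dive(|\nabla u|^{p-2}\nabla u)=|\nabla u|^pu$. It is \emph{stationary} if it is also critical for the energy $E_p$ under deformations of the domain. The energy and its derivative in $p$, which we call the \emph{entropy}, are
\[
E_p(u)=\int_M|\nabla u|^p,\qquad \Ent_p(u)=\int_M|\nabla u|^p\log|\nabla u| .
\]

A \emph{link} is a nonconstant weakly $k$-harmonic map $\varphi:S^{k-1}\to S^{k-1}$. Let $\cE_k$ be the set of energies $\int|\nabla\varphi|^k$ of links. For instance, $\cE_2=\{2\pi d^2: d=1,2,\dots\}$.

An $n$-rectifiable measure $\Theta\,\cH^n|_\Sigma$ is a \emph{stationary varifold} if $\int_\Sigma\dive_\Sigma X\,\Theta\,d\cH^n=0$ for every smooth vector field $X$.

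\subsection{Background}

Naber, Valtorta and Veronelli \cite{NVV} extended Lin's theory of defect measures \cite{Lin} to stationary $p$-harmonic maps into homogeneous targets. They showed that for non-integer $p$ there is no defect measure, and that the singular set has Minkowski codimension at least $\lfloor p\rfloor+1$. Wang \cite{Wang} had proved related results for Ginzburg--Landau approximations. These estimates come from compactness arguments at a fixed exponent, and they do not describe what happens as $p$ approaches an integer. At an integer exponent the picture is much less rigid. For $p=2$, the defect measure satisfies an energy identity \cite{NV24}, but it need not be stationary \cite{DLL}, and singular sets can have codimension two \cite{JLY}.

A second motivation comes from min-max theory. Almgren and Pitts \cite{Alm,Pitts} constructed stationary integral varifolds in all codimensions by geometric measure theory. Much work has gone into obtaining such objects as energy concentration sets of solutions of elliptic equations. This was achieved in codimension one with the Allen--Cahn equation \cite{HT,Gua}. In codimension two it was achieved with the Ginzburg--Landau equation \cite{SteGL} and the abelian Higgs model \cite{PS21}. Rivi\`ere's viscosity method \cite{Riv} treats two-dimensional surfaces in any codimension.

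The closest work is that of Stern \cite{Ste}, which treats $k=2$. He proved that the normalized energy of stationary $p$-harmonic maps to $S^1$ converges to the sum of a stationary rectifiable varifold and a diffuse measure. He also showed that min-max gives a nontrivial varifold. Its integrality was left open. This is a real issue: for general Ginzburg--Landau solutions the limiting density need not be an integer \cite{PS23}.

For $k\ge3$, functionals of this type are known to $\Gamma$-converge to the mass \cite{ABO}. Under a cohomological hypothesis, Stern \cite{SteMP} found critical points with energy of order $1/(k-p)$. We know of no earlier result showing that min-max maps concentrate on a stationary rectifiable varifold when $k\ge3$.

\subsection{Main Results}

\begin{theorem}\label{th_main}
There exist $p_i\uparrow k$ and stationary $p_i$-harmonic maps $u_i:M\to S^{k-1}$ such that
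\[
(k-p_i)|\nabla u_i|^{p_i}\,dV\wto\Theta\,\cH^{m-k}|_\Sigma ,
\]
where the limit is a nonzero stationary rectifiable varifold and $\Theta$ is almost everywhere a finite sum of elements of $\cE_k$. If $k=2$, then $\Theta/2\pi$ is almost everywhere an integer.
\end{theorem}

Since $\inf\cE_k>0$, Allard's theorem \cite{All72} shows that an open dense subset of the support is a smooth minimal submanifold of codimension $k$. Theorem \ref{th_main} follows at once from Theorems \ref{th_equal} and \ref{th_minmax} below.

\subsubsection{Results for stationary maps}

\begin{theorem}\label{th_sharp}
For all $\Lambda,\eta>0$ there is $\delta_0(M,k,\Lambda,\eta)>0$ with the following property. If $0<k-p<\delta_0$ and $u:M\to S^{k-1}$ is a stationary $p$-harmonic map with $(k-p)E_p(u)\le\Lambda$, then
\[
(k-p)\Ent_p(u)\le(1+\eta)E_p(u).
\]
\end{theorem}

\begin{theorem}\label{th_equal}
Let $p_i\uparrow k$, and let $u_i:M\to S^{k-1}$ be stationary $p_i$-harmonic maps with
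\begin{equation}\label{eq_hyp}
\Lambda^{-1}\le(k-p_i)E_{p_i}(u_i)\le\Lambda,\qquad
\liminf_{i\to\infty}\frac{(k-p_i)\Ent_{p_i}(u_i)}{E_{p_i}(u_i)}\ge1 .
\end{equation}
Then the conclusions of Theorem \ref{th_main} hold for a subsequence.
\end{theorem}

\begin{remark}
The entropy hypothesis cannot be dropped. On a flat torus, consider maps that wind about $\delta^{-1/2}$ times around a great circle at constant speed. They satisfy the energy bounds, but their energy is uniformly distributed.
\end{remark}

\subsubsection{Results for min-max maps}

\begin{theorem}\label{th_minmax}
There is a sequence of stationary $p_i$-harmonic maps $M\to S^{k-1}$, with $p_i\uparrow k$, that satisfies \eqref{eq_hyp} for some $\Lambda=\Lambda(M,k)$.
\end{theorem}

In particular, the constant $1$ in Theorem \ref{th_sharp} is optimal on every $M$.

\begin{remark}
For $k\ge3$ we prove that the density is quantized by the energies of links. We do not prove that it is an integer multiple of a single constant.
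\end{remark}

\subsection{Sketch of the proof}

The min-max value $c(p)$ is comparable to $1/\delta$. Hence $c'(p)\ge(1-o(1))c(p)/\delta$ along some sequence of exponents. Since the entropy is $\partial_pE_p$, this gives critical points that satisfy \eqref{eq_hyp}. Differentiating a min-max value goes back to Struwe \cite{Str}, and it is central in \cite{Riv}. There it bounds a derivative from above, while here we need a lower bound.

The entropy is essentially bounded by the number of scales at which a typical point, chosen according to the energy, lies in a ball of large normalized energy. At most of these scales the energy sits in a thin tube of codimension $k$. A Pohozaev identity shows that, per unit of logarithmic scale, at least a fraction $\delta$ of the energy of the tube is left behind in the surrounding annulus. Different annuli are disjoint, so the average number of scales is at most about $1/\delta$. Equality forces the map to be a cone over a link on almost every annulus.

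The main difficulty is precision. The curvature of the tube creates errors at least as large as the term of relative size $\delta$ that we want to detect. We remove them by centering the identity on a mollified barycenter of the energy. The use of an approximating submanifold is inspired by \cite{NV24}. A second difficulty is that the density of a tube may be much smaller than $1/\delta$. We show that such tubes occur at few scales.

\subsection{Preliminary properties}\label{sec_pre}

We will also use the approximating functional
\[
E_{p,K}(u)=\int_M|\nabla u|^p+K(1-|u|^2)_+^2,\qquad u:M\to\R^k,\qquad \epsilon=K^{-1/p}.
\]
In this subsection a \emph{solution} is one of two things. It is either a stationary $p$-harmonic map into $S^{k-1}$, in which case $\epsilon=0$ and the potential term is dropped, or a weak solution with $|u|\le1$ of
\begin{equation}\label{eq_GL}
-\dive(|\nabla u|^{p-2}\nabla u)=\tfrac4pK(1-|u|^2)u ,
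\end{equation}
with $K$ large.

Bounded solutions of the $p$-Laplace system with bounded right-hand side satisfy interior $C^{1,\alpha}$ estimates, locally uniformly in $p$; see \cite{Tol,DiB}. Thus solutions of \eqref{eq_GL} satisfy $|\nabla u|\le C/\epsilon$. They minimize the convex functional obtained by freezing the right-hand side, so they are also critical for domain variations.

Let $\mu$ be the energy measure, including the potential. Define $A$ by $A_{\alpha\beta}\,\mu=|\nabla u|^{p-2}\langle\nabla_\alpha u,\nabla_\beta u\rangle\,dV$. Then $A\ge0$ and $\tr A\le1$, with $\tr A=1$ if $\epsilon=0$. For Lipschitz vector fields $X$,
\begin{equation}\label{eq_stat}
\int(\dive X-pA:\nabla X)\,d\mu=0 .
\end{equation}
Let $d_z$ denote the distance from $z$. For suitable $C_M$ and $r_0$ depending on $M$, and for $r\le r_0$, put
\[
\theta(z,r)=e^{C_Mr}r^{p-m}\mu(B_r(z)),\qquad
W(z,r)=r^{p-m-2}\int_{B_r(z)}d_z^2\,A(\nabla d_z,\nabla d_z)\,d\mu .
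\]
The monotonicity formula says that $\theta(z,\cdot)$ is nondecreasing and that
\begin{equation}\label{eq_mono}
\int_0^rW(z,\sigma)\frac{d\sigma}{\sigma}\le C\theta(z,r).
\end{equation}

The next lemma follows the method of \cite{Evans,TW}. We include it because we need uniformity in $p$ and $K$.

\begin{lemma}\label{lem_eps}
There are $\theta_0,\gamma\in(0,1)$ and $C$, depending only on $m$ and $k$, such that the following holds. If $\epsilon\le r\le r_0$ and $\theta(z,r)\le\theta_0$, then $|u|^2\ge\frac12$ on $B_{r/2}(z)$ and
\[
r^{-m}\int_{B_{r/4}(z)}|\nabla u|^{p+\gamma}\le C\Big(r^{-m}\int_{B_r(z)}|\nabla u|^p\Big)^{1+\gamma/p}.
\]
\end{lemma}

\begin{proof}
By monotonicity, $u$ has BMO seminorm at most $C\theta_0^{1/p}$ in $B_{r/2}(z)$. By monotonicity and the gradient bound, $1-|u|^2\le C\theta_0^{1/(m+2)}$ there. The fields $\Omega^{ab}=|\nabla u|^{p-2}(u^b\nabla u^a-u^a\nabla u^b)$ are divergence free, and
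\begin{equation}\label{eq_split}
|u|^2|\nabla u|^p=\sum_{a,b}u^b\,\Omega^{ab}\cdot\nabla u^a+Q,\qquad Q=|\nabla u|^{p-2}|\langle u,\nabla u\rangle|^2 .
\end{equation}
If $\epsilon=0$, then $Q=0$. Otherwise, test \eqref{eq_GL} with $\zeta(|u|^2-c)u$, where $\zeta\ge0$ and $c$ is a constant:
\begin{equation}\label{eq_mod}
2\int\zeta Q+\frac{4K}p\int\zeta|u|^2(1-|u|^2)(c-|u|^2)
\le\int\big||u|^2-c\big|\big(\zeta|\nabla u|^p+|\nabla\zeta||\nabla u|^{p-1}\big).
\end{equation}

Let $B_{2s}\subset B_{r/2}(z)$, let $\zeta$ be a cutoff between $B_s$ and $B_{3s/2}$, and let $c$ be the $\zeta$-weighted mean of $|u|^2$. The second integral in \eqref{eq_mod} is then nonnegative, because $t(1-t)$ decreases on $[\frac12,1]$.

Multiply \eqref{eq_split} by $\zeta$ and write $u^b=\bar u^b+(u^b-\bar u^b)$, where $\bar u$ is the mean on $B_{2s}$. Integrate the constant part by parts. Estimate the other part by the local form of the div-curl inequality of \cite{CLMS},
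\[
\Big|\int b\,\Omega\cdot\nabla f\Big|\le C\|b\|_{BMO}\|\Omega\|_{L^{p'}(B_{2s})}\|\nabla f\|_{L^p(B_{2s})},\qquad \supp b\subset \overline B_{3s/2}.
\]
For any prescribed $\vartheta>0$, and $\theta_0$ small, we obtain
\[
\int_{B_s}|\nabla u|^p\le\vartheta\int_{B_{2s}}|\nabla u|^p+C_\vartheta s^{-p}\int_{B_{2s}}|u-\bar u|^p .
\]
The Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter 6]{Giu} finish the proof.
\end{proof}

Put $\cB_r=\{z:\theta(z,r)>\theta_0\}$. Covering $M\setminus\cB_r$ by balls with bounded overlap gives, for $\epsilon\le r\le r_0$ and $t>0$,
\begin{equation}\label{eq_tail}
\int_{\{|\nabla u|>t\}}|\nabla u|^p\le\mu(\cB_r)+C(tr)^{-\gamma}\mu(M).
\end{equation}

\begin{lemma}\label{lem_cpt}
Let $u_i$ be solutions on an open set $U$, for smoothly converging metrics, with $p_i\to p\le k$ and $\epsilon_i\to0$. Suppose that $\mu_i(U)+\int_U|\nabla u_i|^{p+\gamma'}\le C$ for some $\gamma'>0$. Then a subsequence converges in $W^{1,q}_{loc}$, for every $q<p+\gamma'$, to a weakly $p$-harmonic map $u$ into $S^{k-1}$. Moreover $K_i|u_i|^2(1-|u_i|^2)^2\to0$ in $L^1_{loc}$.
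\end{lemma}

\begin{proof}
Pass to weak limits $u_i\wto u$ and $|\nabla u_i|^{p_i-2}\nabla u_i\wto B$. Then $|u|=1$. Inequality \eqref{eq_mod} with $c=1$ gives the last assertion, and also $Q_i\to0$ in $L^1_{loc}$. The div-curl lemma, applied in \eqref{eq_split}, now gives
\[
\lim\int\zeta|\nabla u_i|^{p_i}=\int\zeta\,B\cdot\nabla u .
\]
By H\"older's inequality this limit is at most $\int\zeta|\nabla u|^p$. Uniform convexity and interpolation give strong convergence. The equations $\dive\Omega^{ab}=0$ pass to the limit, and they are equivalent to weak $p$-harmonicity.
\end{proof}

The following is a version of the gain at non-integer exponents found in \cite{NVV,Wang}.

\begin{lemma}\label{lem_nonint}
If $\delta\ge\delta_*>0$ and $\mu(M)\le\Lambda_*$, then $\mu(\cB_r)\le Cr^{\gamma_1}$. Here $C$ and $\gamma_1>0$ depend only on $M,k,\delta_*,\Lambda_*$.
\end{lemma}

\begin{proof}
We claim that for some small $\sigma$, every set $\cB_{\sigma r}\cap B_r(z)$ with $r\le\sigma$ can be covered by at most $\frac12\sigma^{p-m}$ balls of radius $\sigma r$.

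Otherwise, take counterexamples with $\sigma_i\to0$ and $p_i\to p$, and rescale $r_i$ to $1$. The $\sigma_i$-neighborhoods of the sets in question then carry a definite amount of energy. By monotonicity, a limit measure has a finite $(m-p)$-dimensional density everywhere, and this density is positive on a set of positive measure. By Marstrand's theorem \cite[Theorem 14.10]{Mat}, $m-p$ is then an integer, which it is not.

Iterating the claim covers $\cB_{\sigma^j}$ by $C2^{-j}\sigma^{j(p-m)}$ balls of radius $\sigma^j$. Each has measure at most $C\sigma^{j(m-p)}$.
\end{proof}

Finally, $\cE_k$ is closed and $\inf\cE_k>0$. Indeed, $W^{1,k}(S^{k-1})$ embeds compactly in $C^0$. Testing the equations with differences shows that links of bounded energy converge strongly along subsequences. A solution of small energy lies in an open hemisphere, and integrating its equation shows that it is constant.

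\section{Stationary maps}

In this section $u$ is a stationary $p$-harmonic map and $\delta$ is small.

When we work in a ball of radius $r\le\delta^2$, we use normal coordinates, rescale $r$ to $1$, and multiply $\mu$ by $r^{p-m}$. The metric on $B_{100}$ is then $C\delta^2$-close to the Euclidean one in $C^1$. So \eqref{eq_stat} holds with Euclidean derivatives, up to an error $C\delta^2\|X\|_{C^1}\mu(\supp X)$.

Given an $n$-plane $L$, write $z=(x,y)\in L^\perp\times L$, and put $\tau=(\tr_LA)\,\mu$. Since $0\le A\le I$,
\[
|A(v,e)|\le|v||e|(\tr_LA)^{1/2}\qquad\text{for }v\in\R^m,\ e\in L .
\]
Fix a smooth nonincreasing function $\phi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\phi_\sigma=\phi(\cdot/\sigma)$ and $\chi_\sigma=\sigma\partial_\sigma\phi_\sigma\ge0$.

\subsection{Energy pinching and approximate planes}

Part (a) below is a variant of the best-plane estimate of \cite{NV17}.

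\begin{lemma}\label{lem_plane}
Suppose that $\theta(0,100)\le C_1\Theta$. The following hold, with $C=C(m,C_1)$.
\begin{enumerate}
\item[(a)] Let $Z\subset B_1$ satisfy $\mu(Z)\ge\Theta/C_1$ and $\int_ZW(w,30)\,d\mu(w)\le s\Theta$. Then $\tau(B_{25})\le C(s+\delta^2\Theta)$ for some $n$-plane $L$.
\item[(b)] For any $L$, any $w=(x_w,y_w)\in B_{10}$ and any $\sigma\le12$,
\[
\sigma^{-2}\int_{B_\sigma(w)}|x-x_w|^2d\mu\le C\big(\tau(B_{2\sigma}(w))+\sigma^nW(w,\tfrac52\sigma)+\sigma^n\delta\Theta\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity gives $\mu(B_\sigma(w))\le C\Theta\sigma^n$ for all the balls involved. So the $\sigma$-neighborhood of an $(n-1)$-plane has mass at most $C\Theta\sigma$ in $B_1$. Hence the $n$ largest eigenvalues of the covariance matrix of the measure $\mu|_Z$ are at least $c\Theta$. Let $L$ be the span of the corresponding eigenvectors. For each $z$,
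\[
c\,\Theta\tr_LA(z)\le\int_ZA(z)(z-w,z-w)\,d\mu(w).
\]
Integrating in $z\in B_{25}$ gives (a).

For (b), let $g=(1-|z-w|^2/4\sigma^2)_+^2$ and use $X=g\,(x-x_w)$ in \eqref{eq_stat}. Up to the metric error,
\[
\sigma^{-2}\int\sqrt g\,|x-x_w|^2d\mu=\int g(\delta+p\tr_LA)\,d\mu+p\sigma^{-2}\int\sqrt g\,A(x-x_w,z-w)\,d\mu .
\]
Apply the Cauchy--Schwarz inequality to the last term and absorb.
\end{proof}

We will use a Pohozaev identity centered on the graph $\Gamma$ of a function $h$ over $L$, with $\|h\|_{C^3}\le\ell$ small. Let $\Pi$ be the nearest point projection onto $\Gamma$. Put $d=|z-\Pi z|$, $\omega=\nabla d$ and $A_{\omega\omega}=A(\omega,\omega)$. Let $\tr_\Gamma A$ be the trace of $A(z)$ on $T_{\Pi z}\Gamma$.

Take $X=\psi\,\phi_\sigma(d)(z-\Pi z)$, where $\psi=\zeta\circ\Pi$ and $\zeta$ is a cutoff with $|\nabla\zeta|\le C$. The differential of $z-\Pi z$ is the normal projection up to an error $C\ell d$, and $\nabla\psi$ is tangent to $\Gamma$. Hence
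\begin{equation}\label{eq_poh}
\Big|\int\psi\big[\phi_\sigma(\delta+p\tr_\Gamma A)-\chi_\sigma(1-pA_{\omega\omega})\big]d\mu\Big|
\le C\int_{\supp X}\big[d\,(\ell+(\tr_\Gamma A)^{1/2})+\delta^2\big]d\mu ,
\end{equation}
where $\phi_\sigma$ and $\chi_\sigma$ are evaluated at $d$.

The constant $\beta=\beta(m,k)\in(0,\frac14]$ in the next definition will be fixed in Lemma \ref{lem_low}. No constant before that point depends on it.

\begin{definition}
Let $0<\kappa<1/100$ and $r\le\delta^2$. Put $\Theta=\theta(z,r)$ and $s=\kappa^{-\beta}\delta\Theta$. We say that $z$ is \emph{$\kappa$-pinched at scale $r$} if $0<\theta(z,100r)\le2\Theta$ and
\[
r^{p-m}\int_{B_{10r}(z)}\int_{\kappa^2r}^{60r}W(w,\sigma)\,\frac{d\sigma}\sigma\,d\mu(w)\le s\Theta .
\]
\end{definition}

\begin{lemma}\label{lem_count}
Let $\Theta>0$, $\delta\le\kappa$ and $r_j=\delta^2\kappa^j$. Then
\[
\sum_{j\ge0}\mu\big\{z:\Theta<\theta(z,r_j)\le2\Theta,\ z\text{ is not $\kappa$-pinched at scale }r_j\big\}\le C\kappa^\beta\delta^{-1}\mu(M).
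\]
\end{lemma}

\begin{proof}
For each $z$, the doubling condition can fail only for the first $j$ with $\theta(z,r_j)\le2\Theta$. These failures contribute at most $\mu(M)$.

Let $F_j(w)=\int_{\kappa^2r_j}^{60r_j}W(w,\sigma)\,d\sigma/\sigma$ if $\theta(w,60r_j)\le C\Theta$, and let $F_j(w)=0$ otherwise. By \eqref{eq_mono}, $\sum_jF_j\le C\Theta$. If only the second condition fails at $z$, then
\[
\int_{B_{10r_j}(z)}F_j\,d\mu\ge c\,\kappa^{-\beta}\delta\Theta\,\mu(B_{10r_j}(z)).
\]
Cover these points by such balls with bounded overlap, and sum over $j$.
\end{proof}

\subsection{The approximating submanifold}

\begin{proposition}\label{prop_graph}
There are $N(m)$ and $\kappa_0(m)$ with the following property. Let $\kappa\le\kappa_0$ and $\delta\le\kappa^N$, and let $z$ be $\kappa$-pinched at scale $r$. Put $\lambda=s/\Theta$. Then there are rescaled coordinates, in which $z=(x_0,0)$ with $|x_0|\le1$, and a graph $\Gamma$ over $B^n_5$ with $\|h\|_{C^3}\le C\sqrt\lambda$. On $U=\{|x|<3,\ |y|<3\}$ they satisfy
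\begin{gather}
\int_U(|x|^2+\tr_\Gamma A)\,d\mu\le Cs,\qquad
\int_{U\cap\{d<\sigma\}}d^2\,d\mu\le C\sigma^2s\quad\text{for }\sigma\ge\kappa^2,\label{eq_var}\\
\mu(B_\kappa(w))\ge c\,\Theta\kappa^n\quad\text{for }w\in U\text{ with }d(w)\le\kappa/4 .\label{eq_lower}
\end{gather}
Moreover, let $0\le\zeta\le1$ be supported in $\{|x|\le2,\ |y|\le2\}$, with $|\nabla\zeta|\le C$. Then for $\kappa^2\le\sigma\le\kappa$,
\begin{equation}\label{eq_P}
\delta\int\zeta\,d\mu+p\int\zeta(\phi_\sigma\tr_\Gamma A+\chi_\sigma A_{\omega\omega})\,d\mu\le\int\zeta\chi_\sigma\,d\mu+C\sigma s .
\end{equation}
\end{proposition}

\begin{proof}
Note that $\lambda\le\kappa^{N-1}$, and that $W(w,\sigma)\le C\int_\sigma^{2\sigma}W(w,t)\,dt/t$. Lemma \ref{lem_plane}(a) gives a plane $L$ with $\tau(B_{25})\le Cs$. Choose $w_0\in B_1$ with $W(w_0,30)\le Cs$, and translate in $x$ so that $w_0\in L$. Lemma \ref{lem_plane}(b), first at $w_0$ and then integrated in $w$, gives
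\begin{equation}\label{eq_pairs}
\int_{B_{10}}|x|^2d\mu\le Cs,\qquad
\int_{B_8}\int_{B_{3\sigma}(w)}|x-x_w|^2d\mu\,d\mu(w)\le C\sigma^{n+2}\Theta s
\end{equation}
for $\kappa^2\le\sigma\le1$.

\emph{Step 1: the first two moments.}
Let $\xi\in C_c^\infty(B_8^n)$ and write $\phi=\phi(|x|)$. Let $e_a$ and $e_j$ be orthonormal bases of $L^\perp$ and $L$. Test \eqref{eq_stat} with $\phi\xi e_j$, with $\phi\xi x_ae_j$, and with $\phi\xi e_a$. The bounds on $\tau$ and on $\int|x|^2d\mu$ show that each of
\[
\int\phi\,\partial_j\xi\,d\mu,\qquad
\int\phi\,(x_a\partial_j\xi-p\xi A_{aj})\,d\mu,\qquad
\sum_j\int\phi\,A_{aj}\partial_j\xi\,d\mu
\]
is at most $Cs\|\xi\|_{C^1}$ in absolute value. Combining the last two gives $|\int\phi\,x\,\Delta\xi\,d\mu|\le Cs\|\xi\|_{C^2}$.

Let $\varrho$ be a radial mollifier on $L$ whose support is the closed unit ball and which is positive inside it. For $|y|\le5$ and $\sigma\le2$, define
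\[
m_\sigma(y)=\int\phi\,\varrho_\sigma(y-y')\,d\mu(x',y'),\qquad
b_\sigma(y)=\int\phi\,x'\varrho_\sigma(y-y')\,d\mu(x',y').
\]
Since $\varrho$ is radial, $\sigma\partial_\sigma\varrho_\sigma$ is the Laplacian of a function supported in $\overline B^n_\sigma$ with $C^2$ norm at most $C\sigma^{-n}$. Therefore
\begin{equation}\label{eq_mom}
|m_\sigma(y)-m_2(0)|+|b_\sigma(y)-b_2(y)|\le Cs\sigma^{-n}.
\end{equation}
The number $m_2(0)$ is comparable to $\Theta$. Define $h=b_2/m_2(0)$. By \eqref{eq_pairs} and Cauchy--Schwarz, $\|h\|_{C^3}\le C\sqrt\lambda$. Thus $\tr_\Gamma A\le2\tr_LA+C\lambda$, which gives the first estimate in \eqref{eq_var}.

\emph{Step 2: the variance.}
For $|y|\le4$ let $\pi_y=1_{\{|x'|<\sigma\}}\varrho_\sigma(y-y')\,\mu$, where $\kappa^2\le\sigma\le1$. By \eqref{eq_pairs} and \eqref{eq_mom}, the mass of $\pi_y$ is $m_2(0)+O(s\sigma^{-n-2})$. For $N$ large this is comparable to $\Theta$, and \eqref{eq_lower} follows by taking $\sigma=\kappa/4$.

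Similarly, the $\pi_y$-mean of $x'$ is $h(y)+O(\lambda\sigma^{-n-2})$. For $N$ large this is $h(y)+O(\sigma\sqrt\lambda)$. Also $|h(y')-h(y)|\le C\sigma\sqrt\lambda$ on the support of $\pi_y$. Hence
\[
\int|x'-h(y')|^2d\pi_y\le\frac C\Theta\iint|x'-x''|^2d\pi_y\,d\pi_y+C\sigma^2s .
\]
Integrate in $y$ and use \eqref{eq_pairs}. This gives
\[
\int_{\{|x|<\sigma,\ |y|<3\}}|x-h(y)|^2d\mu\le C\sigma^2s .
\]
Since $|h|\le\kappa^2/2$ and $d\le|x-h(y)|$, the second estimate in \eqref{eq_var} follows for $\sigma\le\frac12$. For larger $\sigma$ it follows from the first.

\emph{Step 3: the Pohozaev inequality.}
By \eqref{eq_var} and Cauchy--Schwarz, the right side of \eqref{eq_poh} is at most $C\sigma s$. Since $|\zeta\circ\Pi-\zeta|\le Cd$, replacing $\psi$ by $\zeta$ on the left costs at most $C\sigma s$. Finally,
\[
\delta\int\zeta(1-\phi_\sigma)\,d\mu\le C\delta\sigma^{-2}s\le C\sigma s .
\]
This proves \eqref{eq_P}.
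\end{proof}

\subsection{Regions of low density}

\begin{lemma}\label{lem_low}
There are $\beta$, $N'\ge2N$ and $\kappa_1$, depending only on $m$ and $k$, such that the following holds. If $\kappa\le\kappa_1$ and $\theta_0\le\theta(z,r)\le2\kappa^{N'}/\delta$, then $z$ is not $\kappa$-pinched at scale $r$.
\end{lemma}

\begin{proof}
Suppose that it is. The hypothesis gives $\delta\le\kappa^N$, so Proposition \ref{prop_graph} applies. It also gives $s\le2\kappa^{N'-1}$.

Let $\psi(y)$ be a cutoff between $B_1^n$ and $B_2^n$. Consider the region
\[
R=\{\kappa^2/2\le|x|\le\kappa,\ |y|\le2\}.
\]
By \eqref{eq_var} on dyadic shells, $\mu(R)\le Cs\log(1/\kappa)$. On $R$ we may replace $\Gamma$ by $L$ in \eqref{eq_P}. The error is at most $\kappa^{-C}\sqrt\lambda\,s$, and this is at most $\kappa s$ if $N'$ is large. From now on $\phi_\sigma$ is evaluated at $|x|$, and $\omega=x/|x|$.

For $\kappa^2\le\sigma_1\le\sigma_2/8\le\kappa/8$, put $\Psi=\psi\,(\phi_{\sigma_2}-\phi_{\sigma_1})$ and $A'=A_{\omega\omega}+\tr_LA$. Let $S$ be the integral of $\psi\,d\mu$ over the two end shells
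\[
\{\sigma_1/2\le|x|\le\sigma_1\}\cup\{\sigma_2/8\le|x|\le\sigma_2\}.
\]
Integrate \eqref{eq_P} against $d\sigma/\sigma$ on $[\sigma_1,\sigma_2]$. Between the end shells we have $\int\phi_\sigma\,d\sigma/\sigma\ge\log4>1$. So
\begin{equation}\label{eq_rad}
p\int\Psi A'\,d\mu\le\int\Psi\,d\mu+CS+C\kappa s .
\end{equation}

We next estimate the angular energy. Let $\bar u$ be the mean of $u$ over the spheres on which $|x|$ and $y$ are constant. These spheres are connected because $k\ge2$. The gradient of $\bar u$ has no angular component, so Young's inequality gives
\[
|\nabla u|^{p-2}\nabla u\cdot\nabla\bar u\le\frac1{p'}\,\frac{1+A'}2\,|\nabla u|^p+\frac1p|\nabla\bar u|^p .
\]
By Jensen's inequality, $\int\Psi|\nabla\bar u|^p\le\int\Psi|\nabla u|^p$. Test the equation with $\Psi(u-\bar u)$ and use the Poincar\'e inequality on the spheres:
\[
\frac1{2p'}\int\Psi(1-A')\,d\mu\le C\int|x||\nabla\Psi|\,d\mu+\int_R|u-\bar u|\,d\mu+C\kappa s .
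\]
Here the last term contains the metric error. The first term on the right is at most $CS+C\kappa s$.

For $N'$ large, Lemma \ref{lem_eps} applies on the balls of radius $\kappa^2/10$ centered in $R$. Thus $\int_R|\nabla u|^{p+\gamma}\le\kappa^{-C}s^{1+\gamma/p}$. Put $q=(p+\gamma)/\gamma$, so that $q\ge p$. Since $u$ is bounded, $\int_R|u-\bar u|^q\le\kappa^{-C}s$. By H\"older's inequality,
\[
\int_R|u-\bar u|\,d\mu\le\kappa^{-C}s^{1+1/q}\le\kappa s
\]
for $N'$ large. Combining these estimates with \eqref{eq_rad}, and using $p\ge\frac32$, we get
\[
\int\Psi\,d\mu\le CS+C\kappa s .
\]

Let $e_l$ be the integral of $\psi\,d\mu$ over $\{8^{-l}\kappa^{3/2}\le|x|\le8^l\kappa^{3/2}\}$. The last inequality gives
\[
e_l\le C(e_{l+1}-e_l)+C\kappa s\qquad\text{for }1\le l\le c\log(1/\kappa).
\]
Iterating, $e_1\le C\kappa^\alpha s\log(1/\kappa)$ for some $\alpha=\alpha(m,k)\in(0,\frac12)$. Now \eqref{eq_P} at $\sigma=\kappa^{3/2}$ yields
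\[
c\,\delta\Theta\le Ce_1+C\kappa s\le C\kappa^{\alpha-\beta}\log(1/\kappa)\,\delta\Theta .
\]
Fix $\beta=\alpha/2$. For small $\kappa$ this is a contradiction.
\end{proof}

\begin{proposition}\label{prop_low}
There are $a_0,c_1>0$, depending only on $m$ and $k$, such that for $a\le a_0$,
\[
\int_0^{\delta^2}\mu\{\theta_0<\theta(\cdot,r)\le a/\delta\}\,\frac{dr}r\le Ca^{c_1}\delta^{-1}\mu(M).
\]
\end{proposition}

\begin{proof}
For each level $\Theta=2^l\theta_0\le a/\delta$, take $\kappa=(\delta\Theta)^{1/N'}$. By Lemma \ref{lem_low}, no point with $\Theta<\theta(z,r_j)\le2\Theta$ is $\kappa$-pinched at scale $r_j$.

For fixed $z$, the radii with $\Theta<\theta(z,r)\le2\Theta$ form an interval. So Lemma \ref{lem_count} bounds the contribution of this level by $C\log(1/\kappa)\kappa^\beta\delta^{-1}\mu(M)$. Summing over the levels gives the result.
\end{proof}

\subsection{The sharp estimate}\label{sec_sharp}

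\begin{proof}[Proof of Theorem \ref{th_sharp}]
Put $\cN=\int_0^{r_0}\mu(\cB_r)\,dr/r$. This is finite by Lemma \ref{lem_nonint}. Integrating \eqref{eq_tail} with $t=r^{-1-\eta}$ gives, for every $\eta>0$,
\begin{equation}\label{eq_entN}
\Ent_p(u)\le(1+\eta)\cN+C_\eta\mu(M).
\end{equation}
It remains to estimate $\delta\cN$.

Fix $a\le a_0$, then $\kappa$ small, and then $\delta$ small. We write $o(1)$ for quantities that vanish on letting $\delta\to0$, then $\kappa\to0$, and then $a\to0$. Put
\[
T=\log(1/\kappa),\qquad r_j=\delta^2\kappa^j,\qquad S_j=\{\theta(\cdot,r_j)>a/\delta\}.
\]
Let $P_j$ be the set of points of $S_j$ that are $\kappa$-pinched at scale $r_j$.

Since $\theta\le C\Lambda/\delta$, the number of dyadic levels above $a/\delta$ is bounded independently of $\kappa$ and $\delta$. Lemma \ref{lem_count} and Proposition \ref{prop_low} therefore give
\begin{equation}\label{eq_most}
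\delta T\sum_j\mu(S_j\setminus P_j)=o(1)\mu(M),\qquad
\delta\cN\le\delta T\sum_j\mu(P_j)+o(1)\mu(M).
\end{equation}

For each $j$, take a partition of unity on $M$ whose members have supports of diameter at most $r_j$ and gradients at most $C/r_j$. Choose it so that each ball of radius $10r_j$ meets boundedly many supports. Call a member $\zeta$ \emph{good} if its support contains a point $z\in P_j$.

For a good $\zeta$, apply Proposition \ref{prop_graph} at $z$. Integrate \eqref{eq_P} against $d\sigma/\sigma$ on $[8\kappa^2,\kappa/4]$. In the rescaled coordinates,
\begin{equation}\label{eq_cell}
(T-C)\,\delta\int\zeta\,d\mu+D\le\int_{\{4\kappa^2\le d\le\kappa/4\}}\zeta\,d\mu+C\kappa s,
\end{equation}
where
\[
D=\int_{8\kappa^2}^{\kappa/4}\int\zeta(\phi_\sigma\tr_\Gamma A+\chi_\sigma A_{\omega\omega})\,d\mu\,\frac{d\sigma}\sigma\ge0 .
\]
Let $w\in\supp\zeta$ satisfy $4\kappa^2\le d(w)\le\kappa/4$. Then $\theta(w,\kappa^2)\le C(\kappa,\Lambda)$ by \eqref{eq_var}, and $\theta(w,\kappa)\ge ca/\delta$ by \eqref{eq_lower}. In the original coordinates, $w$ therefore belongs to
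\[
Y_j=\{\theta(\cdot,r_{j+2})<\delta^{-1/2}\le\theta(\cdot,r_{j+1})\}.
\]
By monotonicity the sets $Y_j$ are pairwise disjoint.

Undo the rescaling, and let $D_j$ be the sum of the terms $D$ over the good $\zeta$ at scale $r_j$. The errors in \eqref{eq_cell} add up to at most $C\kappa^{1-\beta}\delta\,\mu(\cB_{2r_j})$. Also $\sum_j\mu(\cB_{2r_j})\le C\cN$. Hence, for every $j_0\ge0$,
\begin{equation}\label{eq_sum}
(T-C)\,\delta\sum_{j\ge j_0}\mu(P_j)+\sum_{j\ge j_0}D_j
\le\mu\{\theta(\cdot,r_{j_0})\ge\delta^{-1/2}\}+C\kappa^{1-\beta}\delta\cN .
\end{equation}
Take $j_0=0$, combine with \eqref{eq_most}, and absorb the last term. This gives
\begin{equation}\label{eq_final}
\delta\cN+\sum_jD_j\le(1+o(1))\mu(M).
\end{equation}
Together with \eqref{eq_entN}, this proves the theorem.
\end{proof}

\subsection{The case of equality}

Let $u_i$ satisfy \eqref{eq_hyp}. We use the notation of Section \ref{sec_sharp}, with $a_i$ and $\kappa_i$ tending to zero so slowly that all the terms $o(1)$ there tend to zero. We often omit the index $i$.

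\begin{proposition}\label{prop_scale}
For every $t\in(0,1)$ there are $a'>0$, radii $e^{-t/\delta_i}\le\rho_i\le\delta_i^2$, and sets $Z_i\subset M$ such that, for large $i$,
\[
\mu_i(M\setminus Z_i)\le4t\mu_i(M),\qquad
\delta_i\theta_i(\cdot,\rho_i)\ge a'\ \text{ on }Z_i,\qquad
\sup_{Z_i}W_i(\cdot,30\rho_i)\to0 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq_hyp} and \eqref{eq_entN}, $\delta\cN\ge(1-o(1))\mu(M)$. Then \eqref{eq_most} and \eqref{eq_final} give
\[
\sum_jD_j=o(1)\mu(M),\qquad \delta T\sum_j\mu(P_j)\ge(1-o(1))\mu(M).
\]
Choose even integers $j_0$ with $\delta Tj_0\to t$. The terms with $j<j_0$ contribute at most $(t+o(1))\mu(M)$ to the last expression. So \eqref{eq_sum} yields
\[
\mu\{\theta(\cdot,r_{j_0})\ge\delta^{-1/2}\}\ge(1-t-o(1))\mu(M).
\]
The interval $[r_{j_0},r_{j_0/2}]$ has logarithmic length about $t/2\delta$. Apply Proposition \ref{prop_low} on this interval, with $a'=a'(t)$ small. By monotonicity, the set
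\[
Z^0=\{\theta(\cdot,r_{j_0/2})>a'/\delta\}
\]
satisfies $\mu(M\setminus Z^0)\le3t\mu(M)$.

By averaging, choose $j\le j_0/2-2$ with
\[
\mu(S_j\setminus P_j)+\frac{D_j}{\delta T}=o(1)\mu(M).
\]
For large $i$ we have $Z^0\subset S_j$.

Consider a good $\zeta$ at scale $r_j$, in its rescaled coordinates. Let $d(w)\le\kappa^2$, $\kappa^{3/2}\le\sigma\le\kappa/16$ and $z\in B_\sigma(w)$. Write
\[
z-w=(z-\Pi z)+(\Pi z-\Pi w)-(w-\Pi w).
\]
The middle vector is within $C\sqrt\lambda\,\sigma^2$ of a vector in $T_{\Pi z}\Gamma$ of length at most $C\sigma$. Therefore, at $z$,
\[
A(z-w,z-w)\le C\big(d(z)^2A_{\omega\omega}+\sigma^2\tr_\Gamma A+\lambda\sigma^4+d(w)^2\big).
\]
Integrate in $z$ and $w$. Use $\zeta(w)\le\zeta(z)+C\sigma$, and use \eqref{eq_var} for the error terms and for the region $d(z)<8\kappa^2$. We obtain
\begin{multline*}
\int_{\{d\le\kappa^2\}}\zeta\,W(\cdot,\sigma)\,d\mu
\le C\Theta\int_{\{8\kappa^2\le d<2\sigma\}}\zeta\,\frac{d^2}{\sigma^2}A_{\omega\omega}\,d\mu\\
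+C\Theta\int\zeta\,\phi_{4\sigma}\tr_\Gamma A\,d\mu+C\Theta\Big(\sigma+\frac{\kappa^4}{\sigma^2}\Big)s .
\end{multline*}
The integral of the right side against $d\sigma/\sigma$ on $[\kappa^{3/2},\kappa/16]$ is at most $C\Theta(D+\kappa s)$. Moreover,
\[
\int_{\{d>\kappa^2\}}\zeta\,d\mu\le C\kappa^{-4}s=o(1)\Theta .
\]

Now sum over the good $\zeta$, using $\Theta\le C\Lambda/\delta$. Outside a subset of $P_j$ of measure $o(1)\mu(M)$, the integral of $W(\cdot,\sigma r_j)$ against $d\mu\,d\sigma/\sigma$ is at most
\[
C\big(D_j/\delta+\kappa^{1-\beta}\mu(M)\big)=o(1)\,T\mu(M).
\]
The range of $\sigma$ has logarithmic length about $T/2$. So for a suitable $\sigma$, the function $W(\cdot,\sigma r_j)$ is $o(1)$ on all of $Z^0$ except for a set of measure $o(1)\mu(M)$. Remove that set from $Z^0$, and put $\rho=\sigma r_j/30$. Then $\rho\ge r_{j_0/2}\ge e^{-t/\delta}$ for large $i$.
\end{proof}

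Let $Z_i'$ be the set of $z\in Z_i$ with $\mu_i(Z_i\cap B_{\rho_i}(z))\ge\frac12\mu_i(B_{\rho_i}(z))$. A covering argument gives $\mu_i(M\setminus Z_i')\le Ct\mu_i(M)$.

\begin{lemma}\label{lem_link}
Let $z_i\in Z_i'$, and rescale $B_{\rho_i}(z_i)$ to $B_1$. Along a subsequence, $\delta_i\mu_i\wto E\,\cH^n|_L$ in $B_6$, for some $n$-plane $L$ through the origin and some $E\in\cE_k$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_plane} with $\Theta=1/\delta_i$ and $Z=Z_i\cap B_1$. After rotations,
\[
\tau_i(B_{25})\to0,\qquad \int_{B_{10}}|x|^2d\mu_i\le C .
\]
Since $W_i(0,30)\to0$, we also have $\int_{B_{10}}A_i(x,x)\,d\mu_i\to0$.

Pass to a limit $\mu_\infty$ of $\mu_i$ on $B_{10}\setminus L$. Test \eqref{eq_stat} with $\xi e$, for $e\in L$, and with $\xi x$, where $\xi$ is supported away from $L$. In the limit,
\[
\int\partial_e\xi\,d\mu_\infty=0,\qquad \int x\cdot\nabla\xi\,d\mu_\infty=0 .
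\]
So $\mu_\infty$ is invariant under translations along $L$ and under dilations in $x$. It follows that $\mu_\infty(B_\sigma(w))\le C\sigma^{n+1}$, locally uniformly away from $L$.

Thus Lemmas \ref{lem_eps} and \ref{lem_cpt} apply on small balls. On $\{0<|x|<7,\ |y|<7\}$, the maps converge strongly to a weakly $k$-harmonic map. Its radial derivative and its derivatives along $L$ vanish. So it has the form $\varphi(x/|x|)$, with $\varphi:S^{k-1}\to S^{k-1}$ weakly $k$-harmonic.

Apply \eqref{eq_poh} with $\Gamma=L$ and $\sigma=1$. For $\psi\in C_c^\infty(B_7^n)$,
\[
\lim\delta_i\int\psi\,\phi_1\,d\mu_i=\int\psi\,\chi_1\,d\mu_\infty=\int_{S^{k-1}}|\nabla\varphi|^k\cdot\int\psi\,dy .
\]
The measures $\delta_i\mu_i$ tend to zero away from $L$, so this identifies their limit. The limit is nonzero because $\delta_i\theta_i(0,1)\ge a'$. Hence $\varphi$ is a link.
\end{proof}

\subsection{The limit varifold}

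\begin{proof}[Proof of Theorem \ref{th_equal}]
Pass to limits $\delta_i\mu_i\wto\bar\mu$ and $\delta_iA_i\mu_i\wto\bar A\bar\mu$. Then $\bar\mu\ne0$, $\bar A\ge0$ and $\tr\bar A=1$. Identity \eqref{eq_stat} holds for $(\bar\mu,\bar A)$ with $p=k$.

\emph{Rectifiability and stationarity.}
By monotonicity, $\bar\mu$ has a finite $n$-dimensional density everywhere. This density is positive at accumulation points of the sets $Z_i$. These points carry all but $Ct$ of the mass, and $t$ is arbitrary. So the density is positive $\bar\mu$-almost everywhere. By Preiss's theorem \cite[Theorem 17.8]{Mat}, $\bar\mu=\Theta\,\cH^n|_\Sigma$ is rectifiable.

Fix a point $z\in\Sigma$ at which $\bar\mu$ has a tangent plane $P$, with multiplicity $\Theta(z)$, and which is a Lebesgue point of $\bar A$. Almost every point has these properties. Blowing up \eqref{eq_stat} shows that $I-k\bar A(z)$ vanishes on $P^\perp$. Since $\bar A(z)\ge0$ has trace one, $k\bar A(z)$ is the projection onto $P^\perp$. So \eqref{eq_stat} says exactly that $\bar\mu$ is a stationary varifold.

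\emph{Blow-up.}
Choose $s_l\to0$, then $t_l=o(s_l^n)$, and then $i_l$ sufficiently large. Let $\nu_l$ be the measure $s_l^{-n}\delta_{i_l}\mu_{i_l}$, in normal coordinates at $z$ dilated by $1/s_l$. Write points as $(x,y)\in P^\perp\times P$. We can arrange that
\[
\nu_l\wto\Theta(z)\cH^n|_P,\qquad \int_{B_4}\tr_PA\,d\nu_l\to0 .
\]
Proposition \ref{prop_scale} and Lemma \ref{lem_link} provide sets $Z_l\subset B_3$ with $\nu_l(B_3\setminus Z_l)\to0$, and radii $\rho_l\to0$, with the following property. For any $w_l\in Z_l$, the measures
\[
\rho_l^{-n}\nu_l(w_l+\rho_l\,\cdot\,)
\]
subconverge in $B_6$ to $E\,\cH^n|_L$, for some plane $L$ through the origin and some $E\in\cE_k$. Here we use that $\cE_k$ is closed. We also use that the two normalizations of the energy differ by a factor in $[e^{-t_l},1]$.

By Fubini's theorem and the upper density bound, we may remove from $Z_l$ a set of vanishing measure so that
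\[
\sup_{w\in Z_l}\rho_l^{-n}\int_{B_{6\rho_l}(w)}\tr_PA\,d\nu_l\to0 .
\]
Then \eqref{eq_stat} shows that every limit above is invariant along $P$. Thus $L=P$.

\emph{Slicing.}
We follow the idea of Allard's strong constancy lemma \cite{All86}. For $|y|<2$ let
\[
f_l(y)=\int\phi(|x'|)\,\varrho_{\rho_l}(y-y')\,d\nu_l(x',y').
\]
Then $f_l\to\Theta(z)$ as distributions. Testing \eqref{eq_stat} with fields parallel to $P$ gives $\nabla f_l=\dive G_l+g_l$, with $G_l,g_l\to0$ in $L^1_{loc}$.

Let $\xi$ be a cutoff equal to $1$ on $B^n_{3/2}$. On that ball, $f_l$ is the sum of three terms: $\Delta^{-1}\dive\dive(\xi G_l)$, $\Delta^{-1}\dive(\xi g_l)$, and a harmonic function. The first two tend to zero as distributions. They also tend to zero in measure, the first by the weak $(1,1)$ estimate for singular integrals. So $f_l\to\Theta(z)$ in measure on $B_1^n$.

We may therefore choose $y_l\in B^n_1$ with $f_l(y_l)\to\Theta(z)$, such that the points outside $Z_l\cap\{|x|\le\frac14\}$ contribute $o(1)$ to $f_l(y_l)$. In the set
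\[
Z_l\cap\{|x|\le\tfrac14,\ |y-y_l|<\rho_l\},
\]
choose a maximal family of points whose $x$-coordinates $x_l^j$ are $4\rho_l$-separated.

For each $j$, the two regions $\{|x-x_l^j|<2\rho_l\}$ and $\{|x-x_l^j|<4\rho_l\}$ both contribute $E_l^j+o(1)$ to $f_l(y_l)$, for some $E_l^j\in\cE_k$. The smaller regions are disjoint, so the number of points is bounded, because $\inf\cE_k>0$. The larger regions cover the displayed set. Hence
\[
\Theta(z)=\lim_l\sum_jE_l^j .
\]
Since $\cE_k$ is closed, $\Theta(z)$ is a finite sum of its elements. For $k=2$, each of these is an integer multiple of $2\pi$.
\end{proof}

\section{Min-max maps}

Let $\cX$ be the set of measurable maps from $M$ to the closed unit ball of $\R^k$, with the $L^2$ topology. Set $E_{p,K}=\infty$ outside $W^{1,p}$. A \emph{sweepout} is a continuous map $y\mapsto F_y$ from $\overline{B_1^k}$ to $\cX$ such that $F_y\equiv y$ when $|y|=1$. Define
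\[
c_K(p)=\inf_F\sup_yE_{p,K}(F_y).
\]
For $k=2$, this is essentially the min-max scheme of \cite{SteGL,Ste}.

\subsection{Estimates on the min-max value}

\begin{proposition}\label{prop_width}
There is $\Lambda=\Lambda(M,k)$ such that $\Lambda^{-1}\le\delta\,c_K(p)\le\Lambda$, provided that $\epsilon<\delta$ and $\epsilon^\delta\le\frac12$.
\end{proposition}

The lower bound combines an estimate in the spirit of \cite{BBN} with a random simplex argument, which is reminiscent of \cite{Gro}.

\begin{proof}
\emph{Upper bound.}
Triangulate $M$. Choose a piecewise affine map $f:M\to\R^k$ that has rank $k$ on each $m$-simplex, and put
\[
F_y=\frac{(1-|y|)f+y}{|(1-|y|)f+y|}.
\]
This is a sweepout with values in the sphere. Its energy is at most $C\sup_{b\in\R^k}\int|f-b|^{-p}\le C/\delta$.

\emph{Lower bound.}
Identify a coordinate ball of $M$ with $B_3\subset\R^m$. Let $u\in\cX$ satisfy $E_{p,K}(u)\le E$. For $\rho\le1$, let $u_\rho(x)$ be the mean of $u$ on $B_\rho(x)$, and put
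\[
\Xi_\rho=\{x\in B_{3/2}:|u_\rho(x)|\le\tfrac34\}.
\]
At a Lebesgue point $x\in\Xi_\rho$ with $|u(x)|\ge\frac78$, the maximal function of $|\nabla u|$ is at least $c/\rho$. The set $\{|u|<\frac78\}$ has volume at most $C\epsilon^pE$. The maximal theorem therefore gives
\begin{equation}\label{eq_bad}
\int_\epsilon^1\rho^{-p}|\Xi_\rho|\,\frac{d\rho}\rho\le CE .
\end{equation}
Since $\int_\epsilon^\delta\rho^{\delta}\,d\rho/\rho\ge c/\delta$, there is $\rho(u)\in[\epsilon,\delta]$ with $\rho(u)^{-k}|\Xi_{\rho(u)}|\le C\delta E$.

Consider a $j$-simplex, $j\le k$, whose vertices are independent and uniformly distributed in $B_1$. It meets a given ball of radius $\rho$ with probability at most $C\rho^{m-j}$. Indeed, if it does, then some vertex lies within $(j+1)\rho$ of the affine span of the center and the other vertices.

The function $u_\rho(x)$ is locally $C/\rho$-Lipschitz in $(x,\rho)$. So $\{|u_\rho|\le\frac58\}\cap B_1$ is covered by $C\rho^{-m}|\Xi_\rho|$ balls of radius $\rho$. The simplex meets this set with probability at most $C\rho^{-j}|\Xi_\rho|$.

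Call a $k$-simplex \emph{bad for $u$} if one of the following holds:
\begin{enumerate}
\item[(i)] it meets $\{|u_{\rho(u)}|\le\frac12\}$;
\item[(ii)] its boundary meets $\{|u_\rho|\le\frac12\}$ for some $\rho\in[\epsilon,\delta]$.
\end{enumerate}
Event (i) has probability at most $C\delta E$. In case (ii), the boundary meets $\{|u_{\rho'}|\le\frac58\}$ for all $\rho'\in[\rho,(1+c)\rho]$. By \eqref{eq_bad}, event (ii) has probability at most
\[
C\int_\epsilon^{2\delta}\rho^{1-k}|\Xi_\rho|\,\frac{d\rho}\rho\le C\delta^{1-\delta}E\le C\delta E .
\]

Now let $F$ be a sweepout with all energies at most $E$. Identify $\overline{B_1^k}$ with a cube, and triangulate it with vertex degrees bounded in terms of $k$. Pick a point $y_\Delta$ in each $k$-simplex $\Delta$. Make the triangulation so fine that
\[
|(F_y)_\epsilon-(F_{y_\Delta})_\epsilon|\le\tfrac14\quad\text{on }B_1,\text{ for all }y\in\Delta .
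\]
Assign independent uniform points of $B_1$ to the vertices, and extend to a piecewise affine map $x(y)$.

The event that $x(\Delta)$ is bad for $F_{y_\Delta}$ has probability at most $C\delta E$. It is independent of the family of all such events for simplices that share no vertex with $\Delta$. So if $\delta E$ is smaller than a constant depending on $M$ and $k$, the Lov\'asz local lemma \cite{EL} gives a choice of $x$ for which none of these events occurs.

For this choice put $g(y)=(F_y)_\epsilon(x(y))$. On each $\partial\Delta$, the map $g$ is homotopic in $\R^k\setminus\{0\}$ to $(F_{y_\Delta})_\epsilon\circ x$. Since (ii) fails, it is also homotopic to $(F_{y_\Delta})_{\rho(F_{y_\Delta})}\circ x$. Since (i) fails, this last map extends over $\Delta$ without zeros. Thus $g$ has degree zero on every $\partial\Delta$. But $g$ is the identity on $\partial B_1^k$, so these degrees add up to one. This contradiction proves the lower bound.
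\end{proof}

\subsection{Critical points of large entropy}

\begin{lemma}\label{lem_struwe}
The function $c_K$ is continuous. For every $p$ there is a solution $u$ of \eqref{eq_GL} with
\[
E_{p,K}(u)=c_K(p),\qquad
\Ent_p(u)\ge\limsup_{h\downarrow0}\frac{c_K(p+h)-c_K(p)}h .
\]
\end{lemma}

\begin{proof}
For $u\in\cX$, let $\cP u$ be the minimizer of
\[
v\longmapsto E_{p,K}(v)+4K\|v-u\|_{L^2}^2 .
\]
This functional is uniformly convex on $L^2$, so $\cP$ is well defined and Lipschitz in $L^2$. Projection onto the unit ball shows that $\cP u\in\cX$. Constant maps into the sphere are fixed by $\cP$. So $\cP$ sends sweepouts to sweepouts, and
\begin{equation}\label{eq_prox}
E_{p,K}(\cP u)+4K\|\cP u-u\|_{L^2}^2\le E_{p,K}(u).
\end{equation}

The map $v=\cP u$ solves \eqref{eq_GL} with the bounded term $\frac8pK(u-v)$ added to the right side. Hence $\cP(\cX)$ is bounded in $C^{1,\alpha}$, locally uniformly in $p$. It follows that, uniformly for $v\in\cP(\cX)$,
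\begin{equation}\label{eq_taylor}
E_{p+h,K}(v)=E_{p,K}(v)+h\Ent_p(v)+O(h^2).
\end{equation}
In particular $c_K(p+h)\le c_K(p)+Ch$. The inequality $t^p\le t^{p+h}+h$ gives $c_K(p)\le c_K(p+h)+Ch$. Thus $c_K$ is continuous.

Let $h\downarrow0$ along a sequence that realizes the upper limit. Take a sweepout $F$ with $\sup_yE_{p,K}(F_y)\le c_K(p)+h^2$. Choose $y$ such that $v_h=\cP F_y$ satisfies
\[
E_{p+h,K}(v_h)\ge c_K(p+h)-h^2 .
\]
By \eqref{eq_prox} and \eqref{eq_taylor},
\[
E_{p,K}(v_h)\to c_K(p),\qquad \|v_h-F_y\|_{L^2}\to0,\qquad
\Ent_p(v_h)\ge\frac{c_K(p+h)-c_K(p)}h-Ch .
\]
Any $C^1$ limit of the maps $v_h$ has the required properties.
\end{proof}

\subsection{Existence of stationary maps}

\begin{proof}[Proof of Theorem \ref{th_minmax}]
Fix small $\eta,\delta_1>0$. Choose $\delta_2<\delta_1$ with $(\delta_1/\delta_2)^\eta>\Lambda^2$, where $\Lambda$ is the constant of Proposition \ref{prop_width}. Let $I=[k-\delta_1,k-\delta_2]$.

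For all large $K$, that proposition shows that the continuous function $(k-p)^{1-\eta}c_K(p)$ is larger at the right endpoint of $I$ than at the left. So its upper right Dini derivative is positive at some $p_K\in I$. Lemma \ref{lem_struwe} then gives solutions $u_K$ of \eqref{eq_GL} with
\begin{equation}\label{eq_approx}
\begin{gathered}
\Lambda^{-1}\le(k-p_K)E_{p_K,K}(u_K)\le\Lambda,\\
(k-p_K)\Ent_{p_K}(u_K)\ge(1-\eta)E_{p_K,K}(u_K).
\end{gathered}
\end{equation}

Let $K\to\infty$ along a sequence for which $p_K\to p\in I$. Apply \eqref{eq_tail} with $t=r^{-2}$, together with Lemma \ref{lem_nonint}. The radii $r<\epsilon$ need not be considered, because $|\nabla u_K|\le C/\epsilon$. We get
\[
\int_{\{|\nabla u_K|>t\}}|\nabla u_K|^{p_K}\le Ct^{-\gamma_2}\qquad\text{for }t\ge1,
\]
with $C$ and $\gamma_2>0$ independent of $K$. So $\nabla u_K$ is bounded in $L^{p+\gamma'}$ for some $\gamma'>0$. By Lemma \ref{lem_cpt}, a subsequence converges in $W^{1,q}$, for some $q>p$, to a weakly $p$-harmonic map $u:M\to S^{k-1}$.

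The potential energy tends to zero. On $\{|u_K|^2\ge\frac12\}$ this follows from Lemma \ref{lem_cpt}. The complement of that set lies in $\cB_\epsilon$ by Lemma \ref{lem_eps}, and $\mu(\cB_\epsilon)\to0$ by Lemma \ref{lem_nonint}.

Hence \eqref{eq_stat} and \eqref{eq_approx} pass to the limit. The map $u$ is stationary, and
\[
0<k-p\le\delta_1,\qquad
\Lambda^{-1}\le(k-p)E_p(u)\le\Lambda,\qquad
(k-p)\Ent_p(u)\ge(1-\eta)E_p(u).
\]
Letting $\eta$ and $\delta_1$ tend to zero gives the required sequence.
\end{proof}

\end{document}
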